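\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage{typearea}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\F{\mathcal{F}}
\def\eps{\varepsilon}
\def\phi{\varphi}
\def\emptyset{\varnothing}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{COUNTEREXAMPLES TO THE TOPOLOGICAL BIRCH CONJECTURE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The topological Birch conjecture asserts that for every map of the simplex with $r(d+1)$ vertices to $\R^d$, some
$r$ pairwise disjoint faces have images with a common point.
It is known when $r$ or $r+1$ is a prime power or $2r+1$ is a prime.
We disprove it for every other $r$, beginning with $r=34$: there is an $\eta>0$ such that for large $d$ even
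$(r+\eta)d$ vertices are not enough.

For maps to $d$-dimensional polyhedra, we show that the same statement fails whenever $r$ is not a prime power.
\end{abstract}

\maketitle

\section{Introduction}

An {\it almost $r$-embedding} of a simplex is a continuous map $f$ such that
$f(\sigma_1)\cap\dots\cap f(\sigma_r)=\emptyset$ for all pairwise disjoint faces $\sigma_1,\dots,\sigma_r$.
We write $\Delta_E$ for the simplex with vertex set $E$ and identify its faces with the nonempty subsets of $E$.
The topological Tverberg problem asks how large $E$ can be if $\Delta_E$ has an almost $r$-embedding in $\R^d$.

For a prime power $r$ the answer is $(r-1)(d+1)$, see \cite{BSS}, \cite{Oz}, \cite{Vo}.
For other $r$ and large $d$ it is greater \cite{BFZ}.
This rests on the $r$-fold Whitney trick of Mabillard and Wagner \cite{MW}, whose triple-point case was also
discovered, in the setting of ornaments, by Melikhov \cite{Me}.
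Avvakumov, Karasev and Skopenkov \cite{AKS} reached about $\frac{r^2}{r+1}d$ vertices.

Blagojevi\'c, Frick and Ziegler \cite[Conjecture 5.5]{BFZ} conjectured that $|E|=r(d+1)$ is never possible.
For affine maps to the plane this is a theorem of Birch \cite{Bi}, so we call it the {\it topological Birch
conjecture}.
Frick and Sober\'on \cite[\S3]{FS} showed that it holds if $r$ or $r+1$ is a prime power or $2r+1$ is a prime,
which covers all $r\le 33$.
Their argument for general $r$ is incomplete, as explained in their erratum.
We prove that the conjecture is false for all the remaining $r$ (Theorem \ref{t2}).

The main step concerns maps to polyhedra.
For a prime power $r$, the simplex with $r(d+1)$ vertices has no almost $r$-embedding in any $d$-dimensional
polyhedron \cite[Theorem 5.2]{Ka}.
The case of other $r$ is recorded as open in \cite{De}; it is settled by Theorem \ref{t1}.

All maps below are continuous, chains have integer coefficients, and $r\ge2$.
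{\it General position} refers to the following consequence of Sard's theorem.
Let $X$ be a semialgebraic set of $N$-tuples of distinct points of a Euclidean space, and let $P$ be a generic
polynomial map of large degree from this space to $\R^D$.
Then the tuples of $X$ on which $P$ is constant form a set of dimension at most $\dim X-(N-1)D$.
If this number is negative, there are no such tuples, and none for $f+\theta P$, where $f$ and $\theta>0$ are
fixed and smooth near the points involved.

\section{Splitting}

Let $Y$ be a compact subset of a Euclidean space.
Fix a closed symmetric set of nonconstant $r$-tuples of points of $Y$, to be called {\it forbidden}, and a map
$\chi\colon Y^r\to\R^5$ whose first coordinate vanishes exactly on the forbidden tuples.
A finite set $S\subset Y$ is {\it homogeneous} if $|S|$ is a prime power, $S^r$ contains a forbidden tuple, and the
permutations of $S$ preserving $\chi|_{S^r}$ act transitively.
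A map {\it splits} a set or a tuple if it is not constant on it.

\begin{lemma}\label{split}
For every $N_0$ there is a $c=c(r,N_0)$ with the following property.
If $F\colon Y\to\R^D$ splits all homogeneous sets and its fibers have at most $N_0$ points, then there is a
$g\colon Y\to\R^c$ such that $(F,g)$ splits all forbidden tuples.
\end{lemma}

\begin{proof}
For $2\le N\le N_0$ we first define an $S_N$-equivariant map $\psi=(\psi_1,\dots,\psi_N)$ from the $N$-tuples $y$
of distinct points of $Y$ to $(\R^{c_N})^N$, where $c_N$ depends only on $r$ and $N$.
If $N$ is not a prime power, every finite free $S_N$-complex maps equivariantly to the complement of the diagonal in
$(\R^2)^N$ \cite[Theorem 2.2]{AKS}.
Hence so does the configuration space of a Euclidean space, and we let $\psi$ be such a map.
If $N$ is a prime power, reorder $y$ so that $y_i$ comes first, and form the array of the $N^r$ values of $\chi$.
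Let $\psi_i(y)$ consist of the values on this array of finitely many invariant polynomials that separate the orbits
of $S_{N-1}$.
Then $\psi_i(y)=\psi_j(y)$ only if a $\chi$-preserving permutation takes $y_i$ to $y_j$.
So in both cases $\psi(y)$ is off the diagonal whenever the $y_i$ lie in one fiber of $F$ and some forbidden tuple is
made of them.

Call a tuple {\it $\eta$-sparse} if its points are at least $\eta$ apart.
Let $\eta_2>0$ be a lower bound for the diameters of forbidden tuples.
Given $\eta_N$, by compactness we can choose $\kappa_N>0$ and then $0<\eta_{N+1}<\eta_N/8$ so that for every
$\eta_N$-sparse $N$-tuple $y$:
\begin{itemize}
\item[(a)] if $y$ lies in a fiber of $F$ and its $\eta_{N+1}$-neighborhood contains a forbidden tuple, then
$\psi(y)$ has diameter greater than $2\kappa_N$;
\item[(b)] moving the points of $y$ by at most $2\eta_{N+1}$ moves each $\psi_i(y)$ by less than $\kappa_N$.
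\end{itemize}
Starting from $F_{N_0+1}=F$, we construct $F_N=(F_{N+1},g_N)$, where $g_N\colon Y\to\R^{c_N}$, so that no fiber of
$F_N$ contains both a forbidden tuple and an $\eta_N$-sparse $N$-tuple.
Then $F_2$ is the desired map.

Let $X$ be the compact set of $\eta_N$-sparse $N$-tuples that share a fiber of $F_{N+1}$ with a forbidden tuple.
By the induction hypothesis, the fiber through $y\in X$ lies in the open $\eta_{N+1}$-neighborhood of $y$.
In particular, (a) applies to $y$.
Also, if $y,y'\in X$ and $y_i=y'_j$, then the points of $y$ and $y'$ can be matched up within distance
$\eta_{N+1}$, with $y_i$ matched to $y'_j$.
By compactness there is a $\delta>0$ such that the same holds with distance $2\eta_{N+1}$ when
$|y_i-y'_j|<\delta$, and then $|\psi_i(y)-\psi_j(y')|<\kappa_N$ by (b).

Take a partition of unity on $Y$ with supports of diameter less than $\delta$.
To each support assign the vector $\psi_i(y)$ for some $y\in X$ and $i$ with $y_i$ in that support, or $0$ if there
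are none, and let $g_N$ be the resulting combination of these vectors.
Then $|g_N(y_i)-\psi_i(y)|<\kappa_N$ for all $y\in X$, so $g_N$ splits every $y\in X$.
\end{proof}

Let $J_M$ be the join of $M$ sets of $r$ points each, with the $\ell^1$-metric.
A point of $J_M$ has $M$ {\it weights}, one for each factor.
Call an $r$-tuple in $J_M$ forbidden if its points have the same weights and pairwise disjoint supports.

\begin{lemma}\label{join}
Suppose that $r$ is not a prime power, and let $\delta>0$.
For all large $M$ there is a map $g\colon J_M\to\R^c$, with $c\le\delta M$, which splits all forbidden tuples.
\end{lemma}

\begin{proof}
Let $F$ consist of the weights and of a generic polynomial map to $\R^{\lceil\delta M/2\rceil}$.
The $N$-tuples with equal weights form a set of dimension $M-1$, so the fibers of $F$ have at most $1+2/\delta$
points.
Suppose that a fiber contains a homogeneous set $S$.
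A factor of positive weight divides $S$ into $r$ classes, and every forbidden tuple meets each class exactly once.
Averaging over the transitive group, we find that each class has $|S|/r$ points.
This is impossible, since $|S|$ is a prime power and $r$ is not.
Now apply Lemma \ref{split} and discard the weights, which are constant on forbidden tuples.
\end{proof}

\section{The fan}

By a {\it family} we mean a collection $U$ of nonempty subsets of $E$ which is closed under passing to supersets.
A {\it packing} in $U$ consists of $r$ pairwise disjoint members of $U$.
A {\it labeled complex} is a finite simplicial complex $L$ with a family $U_v$ attached to each vertex $v$.
For a simplex $e$ of $L$ let $U_e=\bigcap_{v\in e}U_v$, and for $\sigma\subset E$ let $L_\sigma$ be the subcomplex
of all $e$ with $\sigma\in U_e$.
An augmentation-preserving chain map $\phi\colon C_*(\Delta_E)\to C_*(L)$ is {\it carried} by the $L_\sigma$ if
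$\phi(\sigma)\in C_*(L_\sigma)$ for all $\sigma$.

The {\it fan} is the following multiset $E$ of $rk+1$ vectors in $\R^k$.
For $1\le l\le k$ it contains a set $P_l$ of copies of the basis vector $\mathbf e_l$, called {\it spokes};
here $|P_1|=|P_k|=r$, and $|P_l|=r-1$ otherwise.
For $1\le l<k$ it contains one {\it rim} $s_l=\mathbf e_l-\mathbf e_{l+1}$.
Its bases are the spanning trees of a path whose $k$ vertices are joined to a hub by the spokes.

A family $U$ is {\it $\eps$-good} if there is a function $t\colon U\to[0,1]$ such that for every packing
$\sigma_1,\dots,\sigma_r$ in $U$ and all $i,j$,
\[|t(\sigma_i)-t(\sigma_j)|\le\eps,\qquad t(\sigma_i)>0\Rightarrow\sigma_j\cap P_1\ne\emptyset,\qquad
t(\sigma_i)<1\Rightarrow\sigma_j\cap P_k\ne\emptyset.\]
If all the $\sigma_j$ meet $P_1$, then each meets it in exactly one element, and likewise for $P_k$.
Thus the members of a packing can be told apart at one end of the fan, and they nearly agree on which end to use.

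\begin{lemma}\label{fan}
For every $\eps>0$ there are a $k\ge3$, a labeled complex $L$ of dimension at most $k-1$ whose labels are
$\eps$-good, and a chain map $C_*(\Delta_E)\to C_*(L)$ carried by the $L_\sigma$.
\end{lemma}

\begin{proof}
Fix an integer $q\ge1/\eps$ and let $k=qw+1$, where $w$ is large.
Divide $\{1,\dots,k-1\}$ into consecutive intervals $W_1,\dots,W_q$ of length $w$.
Let $\F_i$ be the family of all spanning subsets of $E$ that contain, for each $j\le i$, a rim $s_l$ with $l\in W_j$.

\medskip\noindent{\it Step 1. Three kinds of good families.}
A {\it flat} is the intersection of $E$ with a linear subspace.
For a flat $X\ne\emptyset,E$ let $U_X$ be the family of all $\sigma$ such that $\sigma\cap X$ spans $X$.
Such a flat is a direct sum of single rims and of parts consisting of all spokes and rims within an interval of the
path.
A part of rank $\ell$ of the second type has $r\ell$ elements if it includes $P_1$ or $P_k$, and $r\ell-1$ otherwise.
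So if $U_X$ contains a packing, then $|X|=r\rk X$, the flat $X$ includes $P_1$ or $P_k$, and the packing partitions
$X$ into bases of $X$.
Hence $U_X$ is $0$-good, with $t\equiv1$ or $t\equiv0$.

Write $E=X_l^-\sqcup\{s_l\}\sqcup X_l^+$, where $X_l^-$ and $X_l^+$ are the flats spanned by
$\mathbf e_1,\dots,\mathbf e_l$ and by $\mathbf e_{l+1},\dots,\mathbf e_k$.
Let $U_l^\pm$ be the corresponding families.
A spanning set belongs to at least one of the two, and to both if it omits $s_l$.
For a sign vector $\omega\in\{\pm\}^{W_i}$ and a set $\A$ of such vectors put
\[V_\omega=\bigcap_{l\in W_i}U_l^{\omega_l},\qquad V_\A=\bigcup_{\omega\in\A}V_\omega.\]
Suppose that any $2r$ or fewer vectors of $\A$ agree in some coordinate.
Then any two packings in $V_\A$ lie in a common $U_l^\pm$.
So it cannot happen that one has a member missing $P_1$ and the other has a member missing $P_k$.
Hence $V_\A$ is $0$-good, again with $t$ constant.

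Finally, $\F_q$ is $\eps$-good.
For $\sigma\in\F_q$ let $\nu(\sigma)$ be the largest $i$ such that $s_l\in\sigma$ and $\sigma\in U_l^-$ for some
$l\in W_i$, or $0$ if there is no such $i$.
Put $t=\nu/q$, and consider a packing in $\F_q$.
Suppose that $\nu(\sigma_1)=i>0$, and take $l$ as in the definition.
The other members omit $s_l$, so the whole packing lies in $U_l^-$ and partitions $X_l^-$ into bases.
Hence all members meet $P_1$.
Since $|X_{l'}^-|=rl'$, they also lie in $U_{l'}^-$ for all $l'<l$.
If $i>1$, each of them contains a rim indexed by $W_{i-1}$; so in any case $\nu(\sigma_j)\ge i-1$ for all $j$.
Next suppose that $\nu(\sigma_1)<q$, and take $s_l\in\sigma_1$ with $l\in W_q$.
Then $\sigma_1\notin U_l^-$, so the whole packing lies in $U_l^+$ and all members meet $P_k$.

\medskip\noindent{\it Step 2. A highly connected complex.}
Let $R$ be the complex with vertex set $\{\pm\}^w$ in which $\A$ is a simplex if, for each $s\le2r$, any $s$ vectors
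of $\A$ agree in at least $3^{1-s}w$ coordinates.
We claim that for large $w$ the subcomplex $R[\Omega]$ induced on any nonempty subcube $\Omega$ is $k$-connected.

By a theorem of Barmak \cite{Ba}, a finite complex is $k$-connected if each subcomplex with at most $2k+2$ vertices
lies in the closed star of a vertex.
Take such a subcomplex of $R[\Omega]$ and a random $\omega\in\Omega$.
Consider a simplex of the subcomplex with $s<2r$ vertices, and the set $T$ of coordinates where they agree.
By Hoeffding's inequality, $\omega$ agrees with them on fewer than $|T|/3$ of these coordinates with probability at
most $\exp(-|T|/18)$, which is exponentially small in $w$.
The number of such simplices is polynomial in $w$.
So some $\omega$ works for all of them, and the claim follows.

\medskip\noindent{\it Step 3. The obstruction.}
Let $L_0$ be the order complex of the flats $X\ne\emptyset,E$, labeled by the $U_X$.
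It has dimension $k-2$.
Barycentric subdivision, followed by sending each set to the flat that it spans, defines a chain map $\phi$ from the
non-spanning faces of $\Delta_E$ to $L_0$, carried by the $(L_0)_\sigma$.
For a $k$-element set $\sigma$ put $\lambda(\sigma)=\phi(\partial\sigma)$.
This cycle is zero unless $\sigma$ spans, because $L_0$ has no $(k-1)$-simplices.

Let $Z(U)$ be the group of $(k-1)$-cocycles on $\Delta_E$ that vanish on all $k$-element sets outside $U$.
For a labeled complex $L$ and a family $\F$ consider the chain complex
\[C_*(L;\F)=\bigoplus_{e\in L}Z(U_e\cap\F)\cdot e,\]
with the simplicial boundary.
An element of $C_j(L;\F)$ is the same as a homomorphism $\mu\colon C_{k-1}(\Delta_E)\to C_j(L)$ which vanishes on
boundaries and on sets outside $\F$, and satisfies $\mu(\sigma)\in C_j(L_\sigma)$.
Thus $\lambda$ is a $(k-2)$-cycle of $C_*(L_0;\F_0)$.

It suffices to find an $L\supset L_0$ with $\eps$-good labels and a $\mu\in C_{k-1}(L;\F_0)$ with
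$\partial\mu=\lambda$.
Indeed, we then get the required chain map to the $(k-1)$-skeleton of $L$ by using $\phi$ on the sets with fewer
than $k$ elements, $\mu$ on those with $k$ elements, and zero on the rest.

Let $R_i$ be the barycentric subdivision of $R$, with coordinates indexed by $W_i$ and with the vertex $\A$ labeled
by $V_\A$.
Put $L_i=L_{i-1}*R_i$.
We will show that

\smallskip
$(*)$ {\it every $(k-2)$-cycle of $C_*(L_{i-1};\F_{i-1})$ is homologous in $C_*(L_i;\F_{i-1})$ to a cycle of
$C_*(L_i;\F_i)$.}
\smallskip

\noindent
Then $\lambda$ is homologous to a cycle of $C_*(L_q;\F_q)$, which bounds in the cone $L$ over $L_q$ with apex labeled
by $\F_q$.
All labels of this $L$ are $\eps$-good by Step 1.

\medskip\noindent{\it Step 4. Proof of $(*)$.}
Let $E'$ be $E$ without the rims indexed by $W_i$.
For $\omega\in\{\pm\}^{W_i}$ define a retraction $\pi_\omega\colon E\to E'$ by sending $s_l$, $l\in W_i$, to a spoke in
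$P_{l+1}$ if $\omega_l=-$, and to a spoke in $P_l$ if $\omega_l=+$.
Say that $\omega$ {\it suits} a flat $X$ if $\pi_\omega^{-1}(X)\subset X$.
This prescribes $\omega_l$ when $X$ includes exactly one of $P_l$ and $P_{l+1}$, and leaves it free otherwise.
Let $e$ be a simplex of $L_{i-1}$, possibly empty (then $U_e$ consists of all nonempty sets).
The flats among its vertices are nested, so the vectors suiting all of them form a nonempty subcube $\Omega_e$.
This subcube can only grow when $e$ is replaced by a face.

Let $\omega\in\Omega_e$, and let $\sigma$ be a $k$-element set with $\pi_\omega(\sigma)\in U_e\cap\F_{i-1}$.
We claim that $\sigma\in U_e\cap\F_{i-1}\cap V_\omega$.
First, $\sigma$ is a basis.%
\footnote{The rims of the tree $\pi_\omega(\sigma)$ divide the $k$ vertices into intervals, each tied to the hub by
one spoke.
In $\sigma$, some intervals are instead tied by a rim to an adjacent interval.
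No two intervals are tied to each other, as a rim replaces only one spoke.
So by following the ties we move in one direction and eventually reach the hub.}
It contains all rims of $\pi_\omega(\sigma)$, so $\sigma\in\F_{i-1}$.
Next, if $\omega$ suits $X$ and $\pi_\omega(\sigma)\in U_X$, then $\sigma\cap X$ is an independent set with at least
$\rk X$ elements, so $\sigma\in U_X$.
This takes care of the flats in $e$.
It also takes care of the other vertices of $e$, because $\omega$ suits $X_l^\pm$ for all $l\notin W_i$.
Finally, for $l\in W_i$ the vector $\omega$ suits $X_l^{\omega_l}$, and $\pi_\omega(\sigma)$ omits $s_l$.
Hence $\sigma\in V_\omega$, as claimed.

Let $\bar Z(U)$ be the group of restrictions to $\Delta_{E'}$ of the cocycles in $Z(U\cap\F_{i-1})$.
The kernel of the restriction is $Z(U\cap\F_i)$, so
\[\bar C_*:=C_*(L_i;\F_{i-1})/C_*(L_i;\F_i)=\bigoplus_{e\in L_i}\bar Z(U_e)\cdot e.\]
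Pulling cocycles back by $\pi_\omega$, we conclude from the claim that
\[\bar Z(U_e\cap V_\A)=\bar Z(U_e)\quad\text{whenever $\A$ meets $\Omega_e$.}\]
Let $R_{i,e}$ be the subcomplex of $R_i$ induced on the vertices $\A$ that meet $\Omega_e$.
The map $\A\mapsto\A\cap\Omega_e$ shows that it is homotopy equivalent to $R[\Omega_e]$, so it is $k$-connected.
Consider the part of $\bar C_*$ lying over $\bigcup_e e*R_{i,e}$, augmented by the empty simplex, and filter it by
$\dim e$.
The quotients of this filtration are direct sums of the complexes $\bar Z(U_e)\otimes\tilde C_*(R_{i,e})$, shifted up
by $\dim e+1$.
They have no homology in degrees up to $k$, so neither does this part of $\bar C_*$.
Thus the image in $\bar C_*$ of any $(k-2)$-cycle of $C_*(L_{i-1};\F_{i-1})$ is a boundary, which proves $(*)$.
\end{proof}

\section{Maps to polyhedra}

\begin{theorem}\label{t1}
If $r$ is not a prime power, then for some $d$ the simplex with $r(d+2)-1$ vertices has an almost $r$-embedding in a
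compact $d$-dimensional polyhedron.
\end{theorem}

\begin{proof}
By Lemma \ref{join} there are $m$ and $c$ with $m\ge r(c+2)$ and a map $g\colon J_{2m}\to\R^c$ that splits all
forbidden tuples.
Choose $\kappa>0$ so that the images of these tuples have diameter at least $4\kappa$.
Then choose $\eps>0$ so that $g$ sends points at distance at most $4\eps$ to points at distance less than $\kappa$.
Take $k$ and $L$ from Lemma \ref{fan}, with a function $t_v$ for each label $U_v$, and put $d=km+c$.

Let $\Delta$ be the simplex on $m$ disjoint copies $E^1,\dots,E^m$ of the fan.
It has $m(rk+1)\ge r(d+2)$ vertices.
We identify $J_{2m}$ with the join of the sets $P_1^b$ and $P_k^b$, $1\le b\le m$.
Let $T$ be the join of $m$ copies of $L$, and let $T_\sigma$ be the join of the complexes $L_{\sigma\cap E^b}$.
The join of $m$ copies of the chain map of Lemma \ref{fan} is carried by the $T_\sigma$.

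Call a face $\sigma$ {\it active} at $y\in T$ if it is one of $r$ pairwise disjoint faces $\sigma_j$ with
$y\in T_{\sigma_j}$ for all $j$.
The points $y$ at which $\sigma$ is active form a subcomplex.
On it we define a map to $J_{2m}$ by
\[p(y,\sigma)=\sum_v y_v\Big(t_v(\sigma\cap E^b)\,[\sigma\cap P_1^b]+
\big(1-t_v(\sigma\cap E^b)\big)\,[\sigma\cap P_k^b]\Big).\]
Here $y_v$ are the nonzero barycentric coordinates of $y$, the vertex $v$ lies in the $b$th copy of $L$, and each
bracket with a nonzero coefficient is a single vertex.
Given faces $\sigma_1,\dots,\sigma_r$ as above, replace $t_v(\sigma_j\cap E^b)$ by $t_v(\sigma_r\cap E^b)$ in each
$p(y,\sigma_j)$.
Since the labels are $\eps$-good, this moves each point by at most $2\eps$ and produces a forbidden tuple.
If $\sigma\subset\sigma_1$ and $y\in T_\sigma$, then $\sigma$ can take the place of $\sigma_1$, and the forbidden
tuple stays the same.
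Hence $p(y,\sigma)$ is within $4\eps$ of $p(y,\sigma_1)$.

Let $O_\sigma$ consist of all $(y,z)\in T_\sigma\times\R^c$ such that $|z-g(p(y,\sigma'))|<\kappa$ for every
$\sigma'\supset\sigma$ that is active at $y$.
These sets increase with $\sigma$, and $O_\sigma$ is open in $T_\sigma\times\R^c$.
The fiber of $O_\sigma$ over $y\in T_\sigma$ is convex; it contains $g(p(y,\sigma))$ if $\sigma$ is active at $y$, and
is all of $\R^c$ otherwise.
So the projections $O_\sigma\to T_\sigma$ are homotopy equivalences.
By induction on the faces, our chain map lifts up to homotopy to a singular chain map carried by the $O_\sigma$.
Moreover, for pairwise disjoint $\sigma_1,\dots,\sigma_r$ the sets $O_{\sigma_j}$ have no common point $(y,z)$, or
else $g$ would send a forbidden tuple into the open $2\kappa$-ball about $z$.

It remains to replace chains by a map.
The union of the supports of the chains assigned to the faces of $\sigma$ is a compact subset of $O_\sigma$.
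Enlarge it to its simplicial neighborhood in a fine triangulation of a large compact part of $T\times\R^c$.
For pairwise disjoint $\sigma_1,\dots,\sigma_r$ these subcomplexes still have no common point.
By the same induction they carry a simplicial chain map $\phi$.
Since $\dim(T\times\R^c)\le d-1$, the triangulation lies in the $(d-1)$-skeleton $\Lambda$ of the simplex on its
vertex set.
Let $\Lambda_\sigma\subset\Lambda$ be induced on the vertices of the subcomplex attached to $\sigma$.
The $\Lambda_\sigma$ have the same intersection property, and they are $(d-2)$-connected.

So there is a cellular map $f$ of the $(d-1)$-skeleton of $\Delta$ with $f(\sigma)\subset\Lambda_\sigma$, and on the
$(d-2)$-skeleton there is a chain homotopy $H$ from $\phi$ to $f_\#$, carried by the $\Lambda_\sigma$.
For a $(d-1)$-face $\sigma$ the chain $f_\#\sigma-\phi\sigma-H\partial\sigma$ is a cycle in $\Lambda_\sigma$.
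As $d\ge3$, the Hurewicz theorem lets us make it zero by changing $f$ inside $\sigma$.
Then $f_\#\partial\tau=\partial\phi\tau=0$ for every $d$-face $\tau$, so $f$ extends over $\tau$ within
$\Lambda_\tau$.
Finally, extend $f$ over each larger face $\sigma$ to the cone over $\Lambda_\sigma$, inside the cone over $\Lambda$.

Restrict $f$ to a face with $r(d+2)-1$ vertices.
Of any $r$ pairwise disjoint faces $\sigma_j$ in it, one has dimension at most $d$.
A common point of their images would therefore lie in the base $\Lambda$ of the cone, hence in every
$\Lambda_{\sigma_j}$.
So there is no such point.
\end{proof}

\section{Maps to Euclidean space}

For an $r$-uniform hypergraph $\Gamma$, let $I(\Gamma)$ be the complex of all sets of vertices that meet each edge at
most once.

\begin{lemma}\label{hyp}
Let $\Gamma$ be a vertex-transitive $r$-uniform hypergraph with at least one edge and with $N$ vertices, where $N$ is
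a power of a prime $p$.
\begin{itemize}
\item[(a)] Every face of $I(\Gamma)$ has at most $N/r$ vertices.
\item[(b)] If $N=2r+1$ and $I(\Gamma)$ has an edge, then $I(\Gamma)$ is a cycle of length $N$.
\item[(c)] If $N=\alpha r+1$ with $\alpha\ge3$, then every subcomplex of $I(\Gamma)$ collapses onto a complex of
dimension at most $\alpha-2$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix an edge $e$ of $\Gamma$ and let $\gamma$ be a random automorphism.
For any set $\sigma$ the expectation of $|\gamma\sigma\cap e|$ is $|\sigma|r/N$.
This gives (a).

In (b), $I(\Gamma)$ is a regular graph of odd order, so it is not bipartite.
A shortest odd cycle has no chords.
If its length is $\ell$, then its translates meet $e$ in at most $(\ell-1)/2$ vertices.
Hence $\ell r/N\le(\ell-1)/2$, that is, $\ell\ge N$.

For (c) it is enough to show that each face $\sigma$ with $\alpha$ vertices has a facet lying in no other such face.
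If not, there are distinct $v_1,v_2,v_3\in\sigma$ and vertices $v'_i\notin\sigma$ such that replacing $v_i$ by $v_i'$
gives a face.
The $v'_i$ are distinct, since otherwise one of them could be added to $\sigma$.
Let $H_i$ be the graph formed by the translates of $\{v_i,v'_i\}$, and let $\delta_i$ be its degree.
If $\gamma v'_i\in e$ and $\gamma v_i\notin e$, then $\gamma\sigma$ misses $e$, and the latter event has probability
$1/N$.
Since $\gamma v_i$ and $\gamma v_i'$ are equally likely to lie in $e$, at most $\frac2N\cdot\frac{N\delta_i}2=\delta_i$
edges of $H_i$ leave $e$.

The components of $H_i$ have order divisible by $p$, and $p\nmid r$, so $e$ is not a union of components.
By Mader's theorem \cite{Ma}, a connected vertex-transitive graph of degree $\delta$ is $\delta$-edge-connected.
So exactly $\delta_i$ edges of $H_i$ leave $e$, and $\gamma v'_i\in e$ whenever $\gamma\sigma$ misses $e$.
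Any two of the $H_i$ are equal or have no common edges.
Hence if $H=H_1\cup H_2\cup H_3$ has degree $\delta$, then exactly $\delta$ edges of $H$ leave $e$, and three of them
are pairwise disjoint.
In particular $\delta\ge3$.
By Mader's theorem again, these $\delta$ edges lie in one component $Q$ of $H$, and so $p\nmid|e\cap Q|$.

Call $B\subset Q$ {\it tight} if exactly $\delta$ edges leave it.
Let $B$ be a smallest tight set with $2\le|B|\le|Q|/2$; one of $e\cap Q$ and $Q\setminus e$ is a candidate.
If $B$ met a translate $B'\ne B$, then by submodularity of cuts $B\cap B'$ and $B\setminus B'$ would be tight, hence
single vertices.
This would give $\delta\ge2\delta-2$, which is false.
So $Q$ is partitioned into translates of $B$, and $p$ divides $|B|$.
Each vertex of $B$ has $\delta/|B|\ge1$ neighbors outside $B$ and at most $|B|-1$ inside.
Therefore $|B|=\delta$ and $B$ is a clique.

As $p\nmid|e\cap Q|$, the set $e$ cuts one of these cliques into nonempty parts of sizes $j$ and $\delta-j$, and
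$j(\delta-j)\le\delta$.
So the edges leaving $e$ form either a star and one more edge, or $K_{2,2}$.
In neither case are three of them pairwise disjoint.
\end{proof}

\begin{theorem}\label{t2}
Suppose that neither $r$ nor $r+1$ is a prime power and that $2r+1$ is not a prime.
Then there is an $\eta>0$ such that for all large $d$ the simplex with $\lceil(r+\eta)d\rceil$ vertices has an almost
$r$-embedding in $\R^d$.
\end{theorem}

Together with \cite[\S3]{FS}, this shows that the topological Birch conjecture holds for a given $r$ and all $d$ if
and only if $r$ or $r+1$ is a prime power or $2r+1$ is a prime.

We will use two cases of Michael's selection theorem \cite[Theorem 1.2]{Mi}.
Let $B$ be a locally compact separable metric space of dimension at most $b$.
Let $O\to B$ be an open subset of a vector bundle, or a bundle of compact polyhedra.
If its fibers are $(b-1)$-connected, then every section over a closed subset of $B$ extends over $B$.

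\begin{proof}
Let $u$ be the number of vertices in Theorem \ref{t1}.
For a large even $m$ put
\[a=um,\qquad K=10ru^3m,\qquad K_*=K-\tfrac K{2u},\qquad D=K+2a-\tfrac m2.\]
Let $E=E_0\sqcup A\sqcup E_1$, where $|E_0|=rK$ and $|A|=|E_1|=ra$.
Thus $|E|=r(D+m/2)$.
We will construct an almost $r$-embedding of $\Delta_E$ in $\R^{D+c+1}$, with $c$ independent of $m$.
Since $D/m$ is also independent of $m$, this implies the theorem.

The join of $rm$ copies of the map of Theorem \ref{t1} is an almost $r$-embedding of $\Delta_{E_1}$ in a polyhedron
whose cone $Q$ has dimension at most $a-m$.
Let
\[Y=\big\{(x,\xi,z)\in[0,1]^{E_0}\times[0,1]^A\times Q\ :\ |\supp x|+|\supp\xi|\le K+a\big\}.\]
Then $\dim Y\le D-m/2$.
Let $\Sigma\subset\Delta_E$ consist of the faces with at most $K+a$ vertices in $E_0\cup A$.
It maps to $Y$ by the barycentric coordinates $x$ and $\xi$ and by the cone over the map of $\Delta_{E_1}$.
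Call an $r$-tuple in $Y$ forbidden if it is the image of $r$ points of $\Sigma$ with pairwise disjoint supports.
Such a tuple is never constant.

It suffices to split all forbidden tuples by a map $Y\to\R^{D+c}$.
Indeed, we then extend the composition $\Sigma\to\R^{D+c}$ over $\Delta_E$ and add the distance to $\Sigma$ as one
more coordinate.
One of any $r$ pairwise disjoint faces lies in $\Sigma$, so this is an almost $r$-embedding.

Let $\theta_1(x)$ and $\theta_2(x)$ be the distances from $x$ to the sets of vectors with at most $\frac{2r}{2r+1}K$
and at most $K_*$ nonzero coordinates, respectively.
Let $\chi(y_1,\dots,y_r)$ consist of the distance to the set of forbidden tuples, the numbers $\|x\|$, $\theta_1(x)$
and $\theta_2(x)$ for the point $y_1$, and the distance between the $(x,z)$-parts of $y_1$ and $y_2$.
By Lemma \ref{split}, we only need a map $F\colon Y\to\R^D$ that splits all homogeneous sets and has fibers of size
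bounded independently of $m$.
We first define it on $Y_*=\{\theta_2(x)=0\}\subset Y$.

\medskip\noindent{\it Step 1. A generic map.}
Let $Y'$ be the set of pairs $(x,z)$ with $|\supp x|\le K_*$; by the support of such a pair we mean $\supp x$.
Let $D'=D-ra$ and let $f\colon Y'\to\R^{D'}$ be a generic polynomial map.
We have $D'\le K$ and $D'-\dim Y'\ge4ru^2m$, so the fibers of $f$ have at most $3u$ points.
For $2\le N\le3u$, consider the $N$-point subsets of fibers whose supports have total size at most $(N-1)K$.
By general position they form a set of dimension at most
\[(N-1)K+N(a-m)-(N-1)D'\ \le\ b_N:=(N-1)(r-1)a+a.\]
Now $b_N\le3ru^2m$, which is less than both $D'-\dim Y'$ and $K/3$.
Hence, by general position again,

\smallskip
(i) {\it each such subset is an entire fiber of $f$, and the total size of its supports exceeds $(N-1)K-K/3$.}

\medskip\noindent{\it Step 2. Special fibers.}
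Let $S$ be a subset of a fiber of $f$ such that $N=|S|$ is a prime power, and $\|x\|$ and $\theta_1(x)$ are constant
on $S$, with $\|x\|>0$.
A nonempty $r$-uniform hypergraph $\Gamma$ on $S$ is {\it admissible} if the points of each edge have pairwise disjoint
supports and the isometries of $S$ preserving $\Gamma$ act transitively.
If there is one, we call $S$ {\it special}.

In that case the points whose supports contain a given element of $E_0$ form a face of $I(\Gamma)$.
Since $r\nmid N$, Lemma \ref{hyp}(a) shows that the supports have total size at most $(N-1)K$.
By (i), $S$ is an entire fiber, $N=\alpha r+1$, and $I(\Gamma)$ has a face with $\alpha$ vertices.
Here $\alpha\ge2$, because $r+1$ is not a prime power.

Let $G(\Gamma)$ be the closed cone of all functions $S\to\R$ that are equal to their maximum outside some face of
$I(\Gamma)$.
Modulo constants it is the open cone over $I(\Gamma)$.
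We will find a map $h\colon Y'\to\R^A$ such that

\smallskip
(ii) {\it $h|_S\notin G(\Gamma)^A$ for every special $S$ and every admissible $\Gamma$.}
\smallskip

Let $B$ be the space of special sets with the Hausdorff metric, let $B_N$ consist of those with $N$ points, and let
$Z\subset Y'$ be the union of all special sets.
Consider a sequence of pairs $(S,\Gamma)$ with $\|x\|$ bounded away from zero.
After passing to a subsequence, we can number the points so that they converge and so that $\Gamma$ and the
transitive group do not change.
Points that merge in the limit form blocks of this group, and the points of an edge do not merge.
So the limit is a special set, and the image of $\Gamma$ is admissible for it.
It follows that $Z\cup\{x=0\}$ is closed, that $B_N$ is locally compact, and that the natural map $Z\to B$ is
continuous.
It also follows that for a continuous $h$, the sets $S$ violating (ii) form a closed subset of $B$.

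We define $h$ on $Z$ by induction on $N$.
Over $B_N$ it is a section of the vector bundle with fiber $(\R^S)^A$, and $\dim B_N\le b_N$.

\medskip\noindent{\it Step 3. The case $N=2r+1$.}
This is the least possible value.
If it occurs, then $N=p^j$ with $j\ge2$.
By Lemma \ref{hyp}(b), $I(\Gamma)$ is a cycle through all points of $S$.
This cycle does not depend on $\Gamma$.%
\footnote{The total size of the supports is at most $2rK$, so $\theta_1$ vanishes at some point of $S$, hence at all of
them.
The common edges of two distinct cycles form a union of paths, which yields $r+1$ points with pairwise disjoint
supports.
Then the total size is at most $rK+r\frac{2r}{2r+1}K\le2rK-K/3$, contrary to (i).}
So it is locally constant on $B_N$, and the structure group of our bundle reduces to the dihedral group $\Pi$ of order
$2N$.

Let $\mathrm T_i\subset\R^S$, $1\le i\le r$, be the plane of harmonics of frequency $i$ on the cycle.
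A nonconstant function in $G(\Gamma)$ has a nonzero component in $\mathrm T_1$.
So it is enough to find a section with values in the unit sphere of $(\mathrm T_2\oplus\dots\oplus\mathrm T_r)^A$.
Note that $2\le N/p\le r$.
The Euler class of $\mathrm T_{N/p}\oplus\mathrm T_{N/p}$ in $H^4(\Pi;\Z)$ vanishes on $\Z/N$, since $N$ divides
$(N/p)^2$.
It also vanishes on $\Z/2$, since a reflection has a nonzero fixed vector.
These are the Sylow subgroups, so the class is zero.
Hence the sphere $S^3$ of this representation receives an equivariant map from a finite $3$-connected complex, the
$4$-skeleton of $E\Pi$.

Our unit sphere is the join of $ra/2$ copies of this $S^3$ and a sphere of dimension $(N-5)ra-1$.
So it receives an equivariant map from a compact polyhedron that is $\big((N-3)ra+ra/2-2\big)$-connected.
Since $b_N=(N-3)ra+a$, the required section exists.

\medskip\noindent{\it Step 4. The case $N=\alpha r+1$, $\alpha\ge3$.}
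Extend $h$ by Tietze's theorem to the union of the special sets with at most $N$ points.
It satisfies (ii) over a closed neighborhood of $\bigcup_{N'<N}B_{N'}$, where we keep it.
Over $B_N$, condition (ii) defines an open subset of the vector bundle.
Modulo constants, its fiber over $S$ is the complement in $\R^{(N-1)ra}$ of $\mathbf G=\bigcup_\Gamma G(\Gamma)^A$.
The number of terms in this union is bounded by some $\tau$ independent of $m$.

Every intersection of these terms is the $ra$-th power of the open cone over a subcomplex of some $I(\Gamma)$.
By Lemma \ref{hyp}(c), its compactly supported cohomology vanishes above degree $(\alpha-1)ra$.
By Mayer--Vietoris, $H_c^j(\mathbf G)=0$ for $j\ge(\alpha-1)ra+\tau$.
Also, $\mathbf G$ has codimension at least $3$, so its complement is simply connected.
By Alexander duality the complement is $n$-connected, where
\[n=(N-1)ra-(\alpha-1)ra-\tau-1=b_N+(r-1)a-\tau-1.\]
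For large $m$ we have $n\ge b_N-1$, so the section extends over $B_N$ with (ii) satisfied.

This completes the induction.
Now multiply $h$ on each special set $S$ by $\|x\|/(1+\max_S|h|)$, which preserves (ii).
Extend it by zero to $\{x=0\}$, and then to all of $Y'$.

\medskip\noindent{\it Step 5. The map $F$.}
On $Y_*$ put
\[F(x,\xi,z)=\big(f(x,z),\ \xi+h(x,z)\big)\in\R^{D'}\times\R^A=\R^D.\]
Each fiber of this map projects injectively into a fiber of $f$, so it has at most $3u$ points.
Suppose that it contains a homogeneous set, and let $S\subset Y'$ be the projection of that set.
By (i), the constant $\|x\|$ is not zero.
So the forbidden tuples define an admissible hypergraph $\Gamma$ on $S$.
For each $v\in A$ the points with $\xi_v>0$ form a face of $I(\Gamma)$, and $\xi_v+h_v$ is constant.
Hence $h|_S\in G(\Gamma)^A$, contrary to (ii).

Extend $F$ to the ambient Euclidean space, smoothly outside $Y_*$.
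Add to it a generic polynomial map multiplied by a smooth nonnegative function that vanishes exactly on $Y_*$.
Since $\dim Y\le D-m/2$, each fiber now has at most $2D/m$ points in $Y\setminus Y_*$.

It remains to consider a homogeneous $N$-point set not contained in $Y_*$.
As $\theta_2$ is constant on it, it is disjoint from $Y_*$.
By Lemma \ref{hyp}(a), applied to its forbidden tuples, each element of $E_0\cup A$ lies in the supports of at most
$(N-1)/r$ of its points.
Hence $NK_*<(N-1)K$, that is, $N>2u$.
For such $N$, the $N$-tuples obeying this bound on supports form a set of dimension at most
\[(N-1)(K+a)+N(a-m)<(N-1)D.\]
By general position $F$ splits all of them.
\end{proof}

\section{Discussion}

The Whitney tricks of \cite{MW} and \cite{Me} cancel intersections of cells of positive codimension.
A simplex with $r(d+1)$ vertices has $r$ pairwise disjoint $d$-faces, so here there is no codimension to work with, and
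the dimension of the simplex itself has to be reduced first.
This is the role of Lemma \ref{fan}, which holds for every $r$.
In Theorem \ref{t1} the arithmetic of $r$ enters only through Lemma \ref{join}, whose proof rests on the equivariant
maps of Avvakumov, Karasev and Skopenkov \cite{AKS}, a strengthening of \"Ozaydin's theorem \cite{Oz}.

Several other ingredients are borrowed.
Adding the distance to a subcomplex as a coordinate is the constraint method of Gromov \cite{Gr} and of Blagojevi\'c,
Frick and Ziegler \cite{BFZ}, and joins of almost $r$-embeddings are also used in \cite{BFZ}.
Coning off the large faces follows \cite[Theorem 5.1]{Ka}, where it is attributed to Volovikov and Shchepin.
Symmetric complexes such as $I(\Gamma)$ were brought into the problem by Frick and Sober\'on \cite{FS} as a source of
obstructions.
Lemma \ref{hyp}(c) explains why the primes $r+1$ and $2r+1$ yield the Birch bound while the larger primes $\alpha r+1$
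do not.

The proof gives no useful estimate of $\eta$, nor of the least $d$ for which the conjecture fails, and it says nothing
about small $d$.
If $q$ is the least prime power greater than $r$, then the topological Tverberg theorem gives $r+\eta\le q-1$.
The best possible $\eta$ remains to be found; for $r=34$ it lies in $(0,2]$.

\end{document}
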